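# Streaming Hamming Distances and Approximate Periods in Polylogarithmic Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $\varepsilon^{-2}\operatorname{polylog} n$ bits suffice to report a $(1\pm\varepsilon)$-approximation of the Hamming distance between a pattern and every window of a streaming text. The pattern is itself read only once. For a pattern of length $m$ and constant $\varepsilon$, the best previous bound was $m^{2/5+o(1)}$. In the same space, one pass over a string of length $n$ suffices to approximate the number of mismatches of every period $p\le n/2$, however large these numbers are. The method also finds all $k$-mismatch periods $p\le n/2$ exactly in $k\operatorname{polylog}n$ bits, improving the previous quadratic dependence on $k$. These space bounds are optimal up to polylogarithmic factors.

## 1. Introduction

We study two closely related streaming problems. Indices start at 0, and $\tilde O$ hides factors polylogarithmic in the total input length $n$.

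**Text-to-pattern distances.** A pattern $P$ of length $m$ is followed by a text $T$. When $T[i+m-1]$ arrives, we must estimate $\operatorname{Ham}(P,T[i..i+m))$. Everything remembered about $P$ counts as space.

**Periodicity with mismatches.** For a string $S$ of length $n$, let
$$\operatorname{mis}(p)=\operatorname{Ham}\big(S[0..n-p),\,S[p..n)\big).$$
An integer $p\ge1$ is a *$k$-mismatch period* if $\operatorname{mis}(p)\le k$.

### Previous results

Distance zero can be detected in polylogarithmic space. This is due to Porat and Porat [PP] for pattern matching, and to Ergün, Jowhari and Sağlam [EJS] for periods $p\le n/2$. Clifford, Kociumaka and Porat [CKP] report all text-to-pattern distances up to $k$ in $\tilde O(k)$ space.

For $(1\pm\varepsilon)$-approximation of all text-to-pattern distances, every previous bound is polynomial in $m$.

| Source | Space |
|---|---|
| Clifford and Starikovskaya, 2016 [CS] | $\tilde O(\varepsilon^{-5}\sqrt m)$ |
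| Starikovskaya, Svagerka and Uznański, 2020 [SSU] | $\tilde O(\varepsilon^{-2}\sqrt m)$ |
| Chan, Golan, Kociumaka, Kopelowitz and Porat, 2020 [CGKKP] | $\tilde O(\varepsilon^{-3/2}\sqrt m)$ |
| Uznański, 2026 [U] | $\min\{\varepsilon^{-8/5}m^{2/5},\ \varepsilon^{-1}m^{1/2}\}\cdot m^{o(1)}$ |
| **This paper** | $\tilde O(\varepsilon^{-2})$ |

The algorithms of [CGKKP] and [U] preprocess the pattern offline.

Ergün, Grigorescu, Sadeqi Azer and Zhou [EGSZ] introduced streaming $k$-mismatch periodicity. They stated space bounds of $O(k^4\log^9n)$, with one pass for $p\le n/2$ and two passes for all $p$. El Ghazi and Starikovskaya [ES] reported gaps in that proof and gave a one-pass algorithm for $p\le n/2$ using $O(k^2\log^3n)$ bits.

### Results

The alphabet is a set of polynomially bounded nonnegative integers. The input is fixed independently of the algorithm's randomness. The lengths $m$ and $n$ are known in advance; for Theorem 1, an upper bound on $n$ suffices. In each theorem, all answers are simultaneously correct with probability $1-n^{-C}$, for any fixed $C$. Let $0<\varepsilon\le1/2$ and $1\le k\le n$.

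**Theorem 1.** There is an algorithm using $\tilde O(\varepsilon^{-2})$ bits that reads $P$ and then $T$, each once. As soon as $T[i+m-1]$ arrives, it reports a $(1\pm\varepsilon)$-approximation of $\operatorname{Ham}(P,T[i..i+m))$.

**Theorem 2.** In one pass over $S$ and $\tilde O(\varepsilon^{-2})$ bits, one can build a summary that gives a $(1\pm\varepsilon)$-approximation of $\operatorname{mis}(p)$ for every $p\le n/2$. With two passes, the same holds for every $p<n$.

**Theorem 3.** In one pass and $\tilde O(k)$ bits, one can list all $k$-mismatch periods $p\le n/2$, together with the positions and symbols of their mismatches. With two passes, one can list all $k$-mismatch periods.

Theorems 1 and 2 also hold for the $\ell_1$ and $\ell_2$ distances.

Applying either theorem to a single comparison of two strings shows that $\Omega(\varepsilon^{-2})$ bits are necessary when those strings have length $\Omega(\varepsilon^{-2})$. This is the one-way gap-Hamming lower bound [JKS]. In Theorem 3, $\Omega(k\log n)$ bits are necessary for one pass when $2<k=o(\sqrt n)$ [EGSZ]. Handling all $p<n$ in one pass requires $\Omega(n)$ bits, even for exact periods [EJS].

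Our results concern space. The time per symbol is polynomial in $n$, which is slower than in the earlier algorithms. The exponent of $\log n$ in the space bound is a large absolute constant that we have not optimized.

### The idea

Fourier sketches estimate the inner product of two vectors under any shift, with error proportional to the product of their norms. Applied to the strings themselves, this error is far too large when the distance is small. We apply such sketches only to *differences of nearly equal substrings*, which we call links.

For every alignment at small distance, we maintain an **exact identity** expressing its difference vector as a sum of polylogarithmically many shifted pieces of links. Approximation is used only to evaluate such a sum, so errors never accumulate.

Two arguments keep the identities short. First, every approximate period is a signed sum of $O(\log n)$ basic ones, and the basis has to change only $O(\log n)$ times per scale. Second, we do not know the basic periods in time to sketch their links near the start of the string. We recover that part from pairs of nearby occurrences of a shorter prefix, and a logarithmic potential bounds the resulting recursion.

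Several ingredients come from earlier work:

- Fourier sampling was used for periodicity by Crouch and McGregor [CM], and for large text-to-pattern distances in [U].
- Lemma 4 adapts the recursive sketches of Braverman and Ostrovsky [BO].
- Passing candidates through successively longer prefixes follows [PP, EJS].
- Lemma 7 is the standard bound on dissociated sets. A different logarithmic family of periods, obtained from gcds, appears in [CKP].
- Lemma 8 extends the two-period hopping argument of [EGSZ].

The only external result used in our algorithms is CountSketch.

## 2. Conventions

Logarithms are base 2. We assume $n\ge128$ and $\varepsilon\ge1/n$, since otherwise we can store the input. *Time $t$* is the moment when $S[0..t)$ has been read.

We regard symbols as vectors in $\mathbb Z^d$, where $d$ and all entries are polynomially bounded. Under the encoding by standard basis vectors, squared Euclidean distance is twice the Hamming distance. The unary encoding gives $\ell_1$, and the identity encoding gives squared $\ell_2$. It therefore suffices to estimate squared Euclidean distances. Put
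$$D_p(y)=S[y+p]-S[y],\qquad \|F\|_I=\Big(\sum_{y\in I}\|F(y)\|_2^2\Big)^{1/2},\qquad \psi(q,z)=\|D_q\|_{[0,z-q)}.$$
Thus $\psi(q,z)$ measures how far $q$ is from being a period of $S[0..z)$. We repeatedly use the identity
$$D_{r+q}(y)=D_r(y+q)+D_q(y).\tag{1}$$

The following parameters are all polylogarithmic in $n$:
$$L=2\lceil\log n\rceil,\qquad N=2L(L+1),\qquad \lambda=32000LN,$$
$$K=256+6L(L+2)^2,\qquad Z=KL(2N+1),\qquad M=64Z.$$
We also put $\gamma=2^{-12}$ and $\delta=\varepsilon/(16L)$.

## 3. A linear sketch for shifted inner products

**CountSketch** [CCF]. For a polynomial-size index set $U$ and an integer $\kappa$, there is a random linear map on $\mathbb R^U$ with $O(\kappa\log n)$ rows, entries in $\{0,\pm1\}$, and a polylogarithmic seed. For any fixed vector $a$, with probability $1-n^{-C}$, it yields estimates of all coordinates of $a$ to within $\|a\|/\sqrt\kappa$. Each estimate is a median of signed counters.

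**Lemma 4.** There is a random linear sketch on $\mathbb R^U$, with $\tilde O(\eta^{-2})$ rows and a polylogarithmic seed, with the following property. Fix $a,b\in\mathbb R^U$ and weights $w\in[-1,1]^U$. From $w$ and the sketches of $a$ and $b$, we can estimate $\sum_iw_ia_ib_i$ to within $\eta\|a\|\|b\|$, with probability $1-n^{-C}$.

*Proof.* Let $j_*=\lceil\log(20|U|)\rceil$. Choose independent functions $\xi_1,\dots,\xi_{j_*}:U\to\{\pm1\}$, each with uniform, pairwise independent values. Let
$$U_j=\{i:\xi_1(i)=\dots=\xi_j(i)=-1\},\qquad U_0=U.$$
Store CountSketches of the restrictions $a^j=a\mathbf 1_{U_j}$, and likewise for $b$.

With probability at least $19/20$, the set $U_{j_*}$ is empty. Since $\mathbf 1_{U_j}-2\cdot\mathbf 1_{U_{j+1}}=\xi_{j+1}\mathbf 1_{U_j}$, in that case
$$\sum_iw_ia_ib_i=\sum_{j<j_*}2^j\sum_i\xi_{j+1}(i)\,w_i\,a^j_i\,b^j_i.\tag{2}$$
Let $\tilde a^j$ consist of the $\kappa$ estimated coordinates of $a^j$ that are largest in absolute value, with zeros elsewhere. Define $\tilde b^j$ in the same way. Our estimator is (2) with these vectors substituted.

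Suppose the two CountSketches at level $j$ succeed. Then $\|\tilde a^j\|\le2\|a^j\|$. Some retained coordinate has true absolute value at most $\|a^j\|/\sqrt\kappa$, so every discarded one has true absolute value at most $3\|a^j\|/\sqrt\kappa$. Thus $\|\tilde a^j-a^j\|_\infty\le3\|a^j\|/\sqrt\kappa$. The same bounds hold for $b$. For coordinatewise products, this gives
$$\|\tilde a^j\tilde b^j-a^jb^j\|\le\|\tilde a^j-a^j\|_\infty\|\tilde b^j\|+\|a^j\|\,\|\tilde b^j-b^j\|_\infty\le\frac{9\|a^j\|\|b^j\|}{\sqrt\kappa}.$$

These vectors and the success event at level $j$ are independent of $\xi_{j+1}$. By pairwise independence and Cauchy–Schwarz, the absolute error at level $j$, counted only on that event, has expectation at most
$$\frac{9\cdot2^j}{\sqrt\kappa}\,\mathbb E\big[\|a^j\|\|b^j\|\big]\le\frac{9\|a\|\|b\|}{\sqrt\kappa}.$$
Take $\kappa=\lceil(180j_*/\eta)^2\rceil$. Markov's inequality gives the required accuracy with probability at least $4/5$. Now take the median of $O(\log n)$ independent copies. ∎

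**Lemma 5.** For $\eta\ge n^{-O(1)}$, there is a random linear map $\Phi$ on functions $[0,n)\to\mathbb R^d$ with the following property. Fix functions $f,f'$, an integer $t$, and an interval $I$ with $I,I+t\subseteq[0,n)$. With probability $1-n^{-C}$, from $\Phi f,\Phi f',I,t$ we can estimate
$$\sum_{y\in I}\langle f(y),f'(y+t)\rangle$$
to within $\eta\|f\|\|f'\|$. For polynomially bounded integer-valued $f$, the seed and $\Phi f$ occupy $\tilde O(\eta^{-2})$ bits.

*Proof.* Let $\zeta=e^{2\pi\mathrm i/n}$. For each coordinate $j$, put $\hat f_j(\omega)=n^{-1/2}\sum_yf_j(y)\zeta^{-\omega y}$. Write $\mathbf 1_I(y)=\sum_{\nu\in\mathbb Z_n}c_\nu\zeta^{\nu y}$. Summing a geometric series gives
$$|c_\nu|\le\beta_\nu:=1/\max(1,|\nu|),$$
where $|\nu|$ is the cyclic distance from 0. By orthogonality, the desired sum equals
$$\sum_{\nu,\omega,j}\frac{c_\nu\zeta^{-(\omega+\nu)t}}{\beta_\nu}\cdot\Big(\sqrt{\beta_\nu}\,\hat f_j(\omega)\Big)\cdot\Big(\sqrt{\beta_\nu}\,\overline{\hat f'_j(\omega+\nu)}\Big).$$

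The first factor has modulus at most 1. The other two factors are vectors indexed by $(\nu,\omega,j)$. They depend $\mathbb R$-linearly on $f$ and $f'$, and do not depend on $I$ or $t$. Their squared norms are $O(\log n)\|f\|^2$ and $O(\log n)\|f'\|^2$.

Let $\Phi$ apply Lemma 4, with accuracy $\Theta(\eta/\log n)$, to the real and imaginary parts of both kinds of vector. The real part of the displayed sum consists of four sums of the form treated in that lemma.

Finally, round the entries of $\Phi$ to multiples of $n^{-C'}$. Each entry can be computed from the seed in polynomial time and polylogarithmic space. The rounded map is still exactly linear, and each coordinate estimate changes by at most $n^{O(1)-C'}\|f\|$. The proof of Lemma 4 remains valid with each $\|a^j\|$ increased by $n^{O(1)-C'}\|f\|$, and similarly for $b^j$. For a large constant $C'$, the extra error is negligible. ∎

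## 4. Links and formulas

The *sketch of a substring* $S[a..b)$ is $\Phi$ applied to that substring, moved to start at 0 and padded with zeros. We can compute it provided that we choose $a$ by time $a$ and choose $b$ by time $b$.

The *link* $(p,[a,b))$ is the restriction of $D_p$ to $[a,b)$. Its sketch is the sketch of $S[a+p..b+p)$ minus the sketch of $S[a..b)$.

We work in parallel at the *radii* $\rho=1,4,16,\dots,\rho_{\max}$. Here $\rho_{\max}=n^{O(1)}$ is at least $\sqrt{2n}$ and bounds the norm of every link. At radius $\rho$, we use the following terms.

- A link is *light* if its norm is at most $6\lambda\rho$.
- An *atom* is a function $y\mapsto\pm\mathbf 1_J(y)D_p(y+t)$, where $J$ is a nonempty interval and $J+t\subseteq I$ for some light link $(p,I)$. It is stored with its own copy of that link's sketch.
- A *formula* for $F$ on an interval is a list of atoms whose sum is exactly $F$ restricted to that interval. The function $D_0=0$ has the empty formula.

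Formulas can be added, negated, shifted and restricted to intervals without changing any sketch.

For an integer $a\ge0$, let $\operatorname{size}_a$ of a formula be the number of its atoms whose interval $J$ meets $[a,\infty)$. Shifting a formula $F$ by $t\ge0$ gives
$$\operatorname{size}_a F(\cdot+t)\le\operatorname{size}_{a+t}F.\tag{3}$$

Every formula we use will have at most $s=16ML$ atoms. Set $\eta=\delta/(6\lambda s)^2$, so that a sketch takes $\tilde O(\varepsilon^{-2})$ bits.

The input determines only polynomially many possible links, intervals and shifts. By a union bound, we may assume that Lemma 5 succeeds for all of them. **From now on we condition on this event, and the analysis is deterministic.** In particular, adaptive choices of links cause no difficulty. Outside this event, the algorithm aborts if it exceeds its space bound.

Expanding the squared norm of a formula into at most $s^2$ inner products, we can estimate it to within $\delta\rho^2$. We can also estimate the squared norm of any sketched link, light or not, with relative error $\eta$. Hence, for any $\tau\ge\rho$, we can *test a link or formula at $\tau$*: the test passes if the norm is at most $\tau$ and fails if the norm exceeds $2\tau$.

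**Lemma 6.** Fix $p$ and $I$. Suppose that each radius either produces a formula for $D_p$ on $I$ with at most $s$ atoms or gives up. Suppose also that radius $\rho$ does not give up when $\|D_p\|_I\le\rho$. Then we obtain a $(1\pm\varepsilon)$-approximation of $\|D_p\|_I^2$.

*Proof.* Use the smallest radius $\rho$ that produces a formula. If $\rho=1$, rounding the estimate gives the exact integer value. Otherwise $\|D_p\|_I>\rho/4$, so the error is at most $16\delta\|D_p\|_I^2$. ∎

## 5. Signed sums of periods

For a set $B$ of integers, let
$$\operatorname{span}B=\Big\{\sum_{r\in B}\sigma_rr:\ \sigma_r\in\{-1,0,1\}\Big\}.$$
A sequence is *independent* if each element lies outside the span of its predecessors. The *greedy basis* of a sequence keeps each element that is outside the span of those already kept. Its span contains the whole sequence.

**Lemma 7.** An independent sequence in $[1,n)$ has at most $L$ elements.

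*Proof.* Its subset sums are distinct. Otherwise, the last element of a nontrivial relation would lie in the span of its predecessors. All the subset sums lie in $[0,n^2)$. ∎

Membership in such a span can be decided by trying all $3^L=n^{O(1)}$ coefficient vectors.

**Lemma 8.** Let $B\subseteq[h,2h)$, let $q\in[h,2h)\cap\operatorname{span}B$, and let $z-u\ge8h$. Then $D_q$ on $[u,z-q)$ is a sum of at most $2|B|$ signed, shifted interval restrictions of the links $(r,[u,z-r))$ with $r\in B$.

*Proof.* Write $q$ as a sum of at most $|B|$ steps $\pm r$. Let $W$ be any interval of $4h$ integers containing $0$ and $q$. We can order the steps so that every partial sum lies in $W$. While both signs remain, take a positive step from the lower half of $W$ and a negative step from the upper half. Once only one sign remains, the walk proceeds monotonically to $q$.

For $u\le y\le z-4h$, use the order for $W=[0,4h)$. For $z-4h<y<z-q$, use the order for $W=(q-4h,q]$. In both cases, the walk from $y$ to $y+q$ stays in $[u,z)$.

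Telescope $S[y+q]-S[y]$ along this walk. A step from $t$ to $t+r$ contributes $D_r(t)$, and the reverse step contributes $-D_r(t)$. ∎

## 6. The components of the algorithm

At radius $\rho$, define
$$\theta(x)=\rho\Big(2-\frac{1+\lfloor\log x\rfloor}{L}\Big)\qquad(1\le x\le n).$$
Then $\rho\le\theta(x)\le2\rho-\rho/L$, and
$$\theta(x')\ge\theta(x)+\rho/L\quad\text{whenever }x'\le x/2.\tag{4}$$

The *matcher* $\mathrm{Match}(\rho,x)$ compares the prefix $S[0..x)$ with later substrings. It handles the alignments $p\ge x/32$, which we call *admissible*.

**Proposition 9.** $\mathrm{Match}(\rho,x)$ partitions $[0,x)$ into at most $K$ intervals, called *pieces*. For each piece $[u,v)$ and each admissible $p\le n-v$, at time $p+v$ it either rejects $p$ or *accepts $p$ at length $v$*. Moreover:

- **(M1)** It accepts if $\|D_p\|_{[0,v)}\le\theta(x)$. It accepts only if $\|D_p\|_{[0,v)}\le\theta(x)+\rho/L$.
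- **(M2)** On accepting, it outputs a formula for $D_p$ on $[0,v)$ such that, for all $a\ge0$,
$$\operatorname{size}_a\le Z+M\log\Big(1+\frac{\gamma v}{a+1}\Big).$$

For a power of two $h\le n/32$, the *tracker* $\mathrm{Track}(\rho,h)$ follows the approximate periods in $[h,2h)$ as the prefix grows.

**Proposition 10.** $\mathrm{Track}(\rho,h)$ assigns a *horizon* $\operatorname{hor}(q)\in[0,n]$ to every $q\in[h,2h)$. For all $z\le n$:

- **(T1)** The horizons take at most $L+3$ distinct values.
- **(T2)** If $\psi(q,z)\le4\rho$, then $\operatorname{hor}(q)\ge z-20h$. If $\psi(q,n)\le4\rho$, then $\operatorname{hor}(q)=n$.
- **(T3)** From time $\min(n,z+20h)$ onward, the tracker can compute $\min(\operatorname{hor}(q),z)$. If $\operatorname{hor}(q)\ge z$, it can also produce a formula for $D_q$ on $[2h,z-q)$ with at most $N$ atoms, and $\|D_q\|_{[2h,z-q)}\le\lambda\rho$.

The tracker's formulas omit the initial interval $[0,2h)$. A third component, $\mathrm{Bridge}(\rho,h)$, supplies it. Each component stores polylogarithmically many sketches and integers.

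The components depend on each other as follows.

- $\mathrm{Track}(\rho,h)$ uses only the accept/reject decisions of $\mathrm{Match}(4\rho,2h)$.
- $\mathrm{Bridge}(\rho,h)$ uses the output of $\mathrm{Match}(\rho,16h)$.
- $\mathrm{Match}(\rho,x)$ uses the trackers and bridges at radius $\rho$ with $h<\gamma x$.

A matcher of length $x$ therefore depends only on matchers of length at most $x/2$. Sections 7–9 form an induction on $x$, simultaneously for all radii.

Components are shared: we run one copy of each, and update them in order of dependence after each symbol. No formula is ever passed between radii.

## 7. The tracker

Fix *checkpoints* $2h=z_0<z_1<\cdots$, ending at $n$, with consecutive gaps in $[8h,16h)$. Put
$$\tau_1=16L\rho,\qquad\tau_2=1000\tau_1.$$

The tracker works in *epochs*. Epoch $e$ starts at a checkpoint $u_e$. It has an implicitly represented set $Q_e\subseteq[h,2h)$ and a stored independent basis $B_e$, with $B_e\subseteq Q_e\subseteq\operatorname{span}B_e$. Its *links at a checkpoint $z>u_e$* are
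$$(r,[u_e,z-r)),\qquad r\in B_e.$$
When these links are light, Lemma 8 gives a formula for $D_q$ on $[u_e,z-q)$ for every $q\in Q_e$.

**Initialization.** Let $u_0=2h$. Let $B_0$ be the greedy basis of the alignments in $[h,2h)$ that $\mathrm{Match}(4\rho,2h)$ accepts at length $2h$. If $\rho=\rho_{\max}$, regard all these alignments as accepted. Put $Q_0=[h,2h)\cap\operatorname{span}B_0$.

By (M1), $Q_0$ contains every $q\in[h,2h)$ with $\|D_q\|_{[0,2h)}\le4\rho$. Also, every $r\in B_0$ has $\|D_r\|_{[0,2h)}\le8\rho$.

**At checkpoint $z=z_i$, for $i\ge1$.** Let $e$ be the newest epoch. Call $e$ *running*. Also call $e-1$ running if $e\ge1$ and $u_e=z_{i-1}$.

1. Test the links at $z$ of all running epochs at $\tau_2$. If any fails, halt permanently, keeping the stored data. Otherwise, declare every $q\in Q_e$ *certified at $z$*.
2. If $z<n$ and some link of epoch $e$ at $z$ fails the test at $\tau_1$, start a new epoch with $u_{e+1}=z$. Let $Q_{e+1}$ consist of those $q\in Q_e$ whose formula on $[u_e,z-q)$ passes the test at $4\rho$. Let $B_{e+1}$ be a greedy basis of $Q_{e+1}$.

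Links that pass step 1 have norm at most $2\tau_2$ and are light. Since the sets $Q_e$ are nested, each $q$ is certified at an initial segment of $z_1,z_2,\dots$. Define $\operatorname{hor}(q)$ as the last such checkpoint, or 0 if there is none.

**Implementation.** For each running epoch, maintain sketches starting at $u_e$ and at $u_e+r$ for $r\in B_e$. Copy the first sketch at time $z-r$ and the second at time $z$. This is possible in epoch 0 as well, because $r$ is reported exactly at time $u_0+r$.

For every epoch $e$, retain its basis, its links at $u_{e+1}$, and its links at the last checkpoint where it was running and step 1 succeeded. From these data we can recompute membership in each $Q_e$.

**Lemma 11.** There are at most $L+1$ epochs.

*Proof.* For each epoch $e$ with a successor, choose $r_e\in B_e$ whose link failed in step 2. Then
$$\|D_{r_e}\|_{[u_e,u_{e+1}-r_e)}>\tau_1.$$
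We show by downward induction that these witnesses, listed in reverse order, are independent.

Suppose the witnesses after $r_e$ are independent, so there are at most $L$ of them. Each such witness $r$ belongs to $Q_{e+1}$, and hence $\|D_r\|_{[u_e,u_{e+1}-r)}\le8\rho$. If $r_e$ were in their span, Lemma 8 would bound the displayed norm by $2L\cdot8\rho=\tau_1$, a contradiction. This completes the induction, and Lemma 7 bounds the number of witnesses by $L$. ∎

**Lemma 12.** If some $q\in[h,2h)$ has $\psi(q,z)\le4\rho$, the tracker does not halt at checkpoint $z$.

*Proof.* Take a running epoch $f$ and $r\in B_f$. Let $z^*<z$ be the last checkpoint at the end of which $f$ was the newest epoch. Then $z-z^*<32h$.

There is an interval $I=[a',a)$ with
$$|I|\ge2h,\qquad a'\le u_f,\qquad z^*-2h<a\le z^*,\qquad\|D_r\|_I\le2\tau_1.$$
We choose it as follows.

- If $z^*>u_f$, take $I=[u_f,z^*-r)$. This link passed step 2 at $z^*$.
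- If $z^*=u_f$ and $f\ge1$, take $I=[u_{f-1},u_f-r)$ and use $r\in Q_f$.
- If $z^*=u_0$, take $I=[0,2h)$.

Put $I_0=[a-q,a)\subseteq I$. Cut $[a,z-r)$ into consecutive intervals $I_1,I_2,\dots$ of length $q$, the last possibly shorter. There are at most 34 of them. The identity
$$D_r(y)=D_r(y-q)+D_q(y-q+r)-D_q(y-q)$$
gives $\|D_r\|_{I_j}\le\|D_r\|_{I_{j-1}}+8\rho$. Therefore
$$\|D_r\|_{[u_f,z-r)}\le35(2\tau_1+272\rho)\le\tau_2,$$
and the link passes step 1. ∎

**Proof of Proposition 10.** A horizon is $0$, $n$, some $u_e$ with $e\ge1$, or the checkpoint preceding the halt. Lemma 11 gives (T1).

If $\psi(q,z)\le4\rho$, then $q$ is certified at every checkpoint $z_i\le z$ with $i\ge1$. Indeed, if there is such a checkpoint, then $q\in Q_0$. Up to time $z$, step 2 never removes $q$, and Lemma 12 excludes halting. Since $z_1<18h$ and the gaps are below $16h$, (T2) follows.

For (T3), let $z_i$ be the first checkpoint with $i\ge1$ and $z_i\ge z$. It occurs by the stated time. At that point we know whether $q$ is certified at $z_i$, and we know its horizon if it is not.

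Suppose it is certified, and let $e$ be the last epoch with $u_e<z_i$. Each epoch $f<e$ has retained links at the checkpoint following $u_{f+1}$. By Lemma 8, they give a formula for $D_q$ on $[u_f,u_{f+1})$. The retained links of epoch $e$ give a formula on $[u_e,z_i-q)$.

Together these formulas cover $[2h,z-q)$ with at most $2L(L+1)=N$ atoms. Each atom has norm at most $2\tau_2$, and $2\tau_2N=\lambda\rho$. ∎

## 8. The bridge

Call an alignment *good* if it is 0 or if $\mathrm{Match}(\rho,16h)$ accepts it at length $16h$. A *bridge* is a pair of good alignments $r_0<r_1$ with
$$h/2<r_1-r_0<5h/2,$$
together with their formulas on $[0,16h)$.

The component $\mathrm{Bridge}(\rho,h)$ divides the alignments into cells $[jh/2,(j+1)h/2)$. For each of the six most recent cells, it keeps the first good alignment and its formula. As soon as two of these form a bridge, it stores that bridge permanently.

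**Lemma 13.**

1. If $r<p$ are good and $p-r\in[h,2h)$, then a bridge is stored by time $p+16h$.
2. Let $q\in[h,2h)$ and $v\ge12h$. Given a bridge and a formula for $D_q$ on $[2h,v)$ with at most $N$ atoms, we can construct a formula for $D_q$ on $[0,v)$ with
$$\operatorname{size}_a\le2N+M\log\Big(1+\frac q{a+1}\Big)\qquad\text{for all }a\ge0.\tag{5}$$

*Proof.* For part 1, the first good alignments in the cells of $r$ and $p$ form a bridge. Their cell indices differ by at most 4.

For part 2, let $R=r_1-r_0$. By (1),
$$D_R(y)=D_{r_1}(y)-D_{r_0}(y+R).$$
For $0\le y<2h$, telescoping gives
$$D_q(y)=\sum_{i=0}^3D_R(y+iR)+D_q(y+4R)-\sum_{i=0}^3D_R(y+q+iR).$$
The middle term is covered by the given formula, because $2h<y+4R<12h$. The other terms expand into 16 shifted copies of the bridge's formulas, all evaluated at positions below $14h$. This extends the given formula to $[0,v)$.

For $a\ge2h$, only the original atoms count, and (5) holds. Suppose $a<2h$, and put $w=h/(a+1)\ge1/2$. Exactly one of the 16 copies is unshifted, and the others are shifted by more than $h/2$. By (M2) and (3), their total contribution to $\operatorname{size}_a$ is at most
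$$16Z+M\log(1+16\gamma w)+15M\log(1+32\gamma).$$
Now $16Z=M/4$ and $15\log(1+32\gamma)<1/4$. Moreover,
$$\log\frac{1+w}{1+16\gamma w}\ge\log\frac{3/2}{1+8\gamma}>\frac12.$$
The contribution is therefore at most $M\log(1+w)$. The two uses of the given formula add at most $2N$ atoms. Since $h\le q$, this proves (5). ∎

The additive term in (5) is $2N$, with no dependence on $Z$. This is what keeps formula sizes from multiplying as the recursion passes through the scales.

## 9. The matcher

Fix $\rho$ and $x$. Let $H$ be the largest power of two that is at most $\max(1,x/128)$.

### 9.1 Choosing the pieces

For a dyadic interval $J=[u,v)$ of length $\ell\le H$, define its *group size* as $g=\max(1,\gamma\ell)$. The *marks* for $J$ are
$$0,\qquad x,\qquad\lceil n/2\rceil,\qquad\text{and }\operatorname{hor}(q)\text{ for }1\le q<g.$$
The mark $\lceil n/2\rceil$ is needed only for periodicity. Call $J$ *clear* if $\ell=1$ or no mark lies in $[u-\ell,v+\ell)$.

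Start with the dyadic intervals of length $H$ that meet $[0,x)$. Repeatedly halve the intervals that are not clear, discarding any that are disjoint from $[0,x)$. The resulting intervals are the pieces. Every piece of length $\ell>1$ satisfies $u>\ell$ and $v+\ell\le x$.

There are at most 256 initial intervals. By (T1), there are at most $(L+2)^2$ distinct marks. Each mark makes at most three intervals of each length not clear. Hence there are at most $K$ pieces.

Call $q\in[0,g)$ *live* for $J$ if $q=0$ or $\operatorname{hor}(q)\ge v+\ell$.

By (T3), at time $\min(n,v+2\ell)$ we know whether $J$ is clear. If it is, we can also identify its live periods and obtain their tracker formulas. Applying this to the ancestors of a piece shows that the piece and all this information are available by time $\min(n,u+3H)$. When $H>1$, this is no later than $p+u$ for every admissible $p\le n-u$. When $H=1$, all pieces are singletons known in advance.

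For each piece, we need sketches of the suffixes of $S[u..v)$ of lengths $1,2,4,\dots,\ell$. Compute these for every dyadic interval in $[0,x)$ of length at most $H$. Discard them when the interval's parent, if it has length at most $H$, is found to be clear. Only $O(1)$ intervals of each length await this decision at any time, and at most $K$ are retained permanently.

### 9.2 Leaders

At length 0, regard every admissible alignment as accepted, with the empty formula. We proceed by induction over the pieces.

Consider a piece $J=[u,v)$ of length $\ell$. Partition the alignments into dyadic *groups* of length $g$. The *leader* of a group is its first alignment $r$ that is accepted at length $u$. It becomes known at time $r+u$, and we store its formula on $[0,u)$.

**Lemma 14.** Let $p\le n-u$ be admissible, with $\|D_p\|_{[0,u)}\le\theta(x)$. Then its group has a leader $r\le p$, and $q=p-r$ is live. From time $p+u$ onward, we can produce a formula for $D_q$ on $[0,v)$ satisfying (5). Also, $\|D_q\|_{[0,v)}\le(\lambda+4)\rho$.

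*Proof.* By induction, $p$ is accepted at length $u$, so the leader exists. The case $q=0$ is trivial. Otherwise, let $h$ be the power of two with $q\in[h,2h)$. Then $h<\gamma\ell$ and $\ell<u$.

By (1) and (M1),
$$\psi(q,u)\le\|D_p\|_{[0,u)}+\|D_r\|_{[0,u)}\le4\rho.$$
By (T2), $\operatorname{hor}(q)\ge u-20h\ge u-\ell$. Since $J$ is clear, it follows that $\operatorname{hor}(q)\ge v+\ell$. Thus $q$ is live, and (T3) gives a formula for $D_q$ on $[2h,v)$, of norm at most $\lambda\rho$. The norm on $[0,2h)$ is at most $\psi(q,u)\le4\rho$.

We have $16h\le\min(u,x/2)$. By (4), both $D_r$ and $D_p$ have norm at most $\theta(16h)$ on $[0,16h)$. Both alignments are admissible for $\mathrm{Match}(\rho,16h)$, so both are good. Lemma 13 supplies a bridge and the required formula. ∎

### 9.3 Processing a group

Let $G$ be a group with leader $r$. Its *candidates* are the alignments $c\in G$ for which $c\ge r$ and $c-r$ is live. They can be enumerated from time $r+u$ onward.

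We sketch the following links.

- The link $(r,[u,v))$.
- For every dyadic interval $G'\subsetneq G$ containing a candidate, the link $(c,[v-2|G'|,v))$, where $c$ is the first candidate in $G'$.

For each link, the earlier substring is one of the stored suffixes of the piece. The later substring starts no earlier than $r+u$, since $2|G'|\le g\le\ell$. We can therefore begin its sketch in time, and it is complete at time $c+v$.

Discard the link for $G'$ after time $\max G'+v$, and discard the group's data after time $\max G+v$. At any time, a piece has $O(1)$ active groups, since $\ell/g\le1/\gamma$. Each group has $O(1)$ active links of each length.

At time $p+v$, reject $p$ if it is not a candidate. Otherwise, let
$$G=G_0\supset G_1\supset\dots\supset G_b=\{p\}$$
be the dyadic intervals within $G$ that contain $p$. Let $c_j$ be the first candidate in $G_j$. Then $r=c_0\le c_1\le\dots\le c_b=p$. Put $q=p-r$ and $q_j=c_j-r$. We build a formula for $D_p$ on $[0,v)$ in segments.

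**The main segment.** On $[0,v-q)$, use
$$D_p(y)=D_r(y+q)+D_q(y).\tag{6}$$
The first term comes from the leader's formula and the link $(r,[u,v))$. The second comes from the tracker and the bridge.

**The remaining segments.** For $j=1,\dots,b$, on $[v-p+c_{j-1},\,v-p+c_j)$, use
$$D_p(y)=D_{c_j}(y+p-c_j)+D_q(y-q_j)-D_{q_j}(y-q_j).\tag{7}$$
This identity follows by expanding the three differences. The first term is covered by the link for $G_j$, because $c_j-c_{j-1}<2|G_j|$. The other two terms involve live periods at positions in $[v-2g,v)\subseteq[2g,v)$. They are covered by tracker formulas with at most $N$ atoms each.

Reject $p$ if a required bridge is missing, or if one of the links for $G_0,\dots,G_b$ fails the test at $3\lambda\rho$. Otherwise all these links are light, and (6) and (7) give a formula. Accept $p$ exactly when its estimated squared norm is at most $\theta(x)^2+\rho^2/L$.

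### 9.4 Proof of Proposition 9

**Size.** We claim that every formula built for the $t$-th piece satisfies
$$\operatorname{size}_a\le tL(2N+1)+M\log\Big(1+\frac{\gamma v}{a+1}\Big).$$
There are at most $L$ segments. Each adds at most $2N+1$ to the first term of the bound inherited from the leader.

By (3), (5) and induction, the logarithmic terms in (6) add up to
$$M\log\Big(1+\frac{\gamma u}{a+q+1}\Big)+M\log\Big(1+\frac q{a+1}\Big)=M\log\Big(1+\frac{\gamma u+q}{a+1}\Big).$$
Since $q\le\gamma\ell$, we have $\gamma u+q\le\gamma v$. This proves the claim, and (M2) follows from $t\le K$. In particular, the formula has at most $2ML\le s$ atoms.

**Soundness.** The estimate has error at most $\delta\rho^2<\rho^2/L$. Acceptance therefore implies
$$\|D_p\|_{[0,v)}^2\le\theta(x)^2+2\rho^2/L\le(\theta(x)+\rho/L)^2.$$

**Completeness.** Suppose $\|D_p\|_{[0,v)}\le\theta(x)$. By Lemma 14, $p$ is a candidate and the required bridge exists. It remains to bound the norms of the links. If $q=0$, they are restrictions of $D_p$, and there is nothing to prove.

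Suppose $q>0$. Identity (7) is valid wherever its terms are defined, including for $j=0$. For $z\in[u,v)$, it gives
$$D_{c_j}(z)=D_p(z-p+c_j)-D_q(z-q)+D_{q_j}(z-q).$$
Here $z-q\in[2g,v)$, because $u>\ell=g/\gamma$. By (T3), each link has norm at most $2\rho+2\lambda\rho\le3\lambda\rho$. All the tests pass, and $p$ is accepted. This proves (M1). ∎

## 10. Proofs of the theorems

At every radius, run the trackers and bridges for all powers of two $h\le n/32$, together with the matchers they use. For each theorem we add one more matcher per radius.

There are $O(L^2)$ components, each storing polylogarithmically many sketches. The total space is therefore $\tilde O(\varepsilon^{-2})$. All enumerations range over sets of polynomial size and fit in this space.

### Proof of Theorem 1

Let $S$ be $P$ followed by $T$, and run $\mathrm{Match}(\rho,m)$ at every radius. The window $T[i..i+m)$ corresponds to the admissible alignment $p=m+i$.

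At time $p+m$, which is when $T[i+m-1]$ has just arrived, every radius $\rho\ge\|D_p\|_{[0,m)}$ produces a formula for $D_p$ on $[0,m)$. Lemma 6 gives the answer.

If $n$ is only an upper bound on the input length, imagine the input padded to length $n$. No answer depends on later symbols. ∎

### Proof of Theorem 2

Run $\mathrm{Match}(\rho,n)$ at every radius, and let $H\le n/128$ be its parameter from Section 9. Put $\mu=\lceil n/2\rceil$. Call $\mu$ and the multiples of $H$ in $[0,n)$ *origins*. There are $O(1)$ origins, and we maintain a running sketch from each.

For each piece $J=[u,v)$, permanently retain the leader and its formula for every group that contains some $p$ with $n-p\in J$ or $n-2p\in J$. There are $O(1)$ such groups per piece.

For each retained leader $r$ with $r+u\le n-r$, also sketch the links
$$(r,[a,n-r))\qquad\text{for all origins }a\in[u,n-r].\tag{8}$$
This is possible in one pass. The leader is known at time $r+u$. That is early enough to copy the running sketch from $a$ at time $n-r$, and to start the sketch of $S[a+r..n)$.

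Now fix a query $p$ and a radius with $\psi(p,n)\le\rho$. We construct a formula for $D_p$ on $[0,n-p)$.

**Case 1: $p<n/32$.** Let $h$ be the power of two with $p\in[h,2h)$. By (T2), $\operatorname{hor}(p)=n$, so the tracker gives a formula on $[2h,n-p)$. Both $0$ and $p$ are good for $\mathrm{Bridge}(\rho,h)$. Lemma 13 extends the formula to $[0,n-p)$.

**Case 2: $n/32\le p\le n/2$.** Here $p\ge4H$.

Let $J'=[u',v')$ be the piece containing $n-p$. Lemma 14 gives a retained leader $r'=p-q'$ and a formula for $D_{q'}$ on $[0,v')$. By (1), we obtain a formula for $D_p$ on $[0,b)$, where $b=u'-q'$. We have
$$b>n-p-2H\qquad\text{and}\qquad b\ge\mu.$$
For the second inequality, note that $n-p\ge\mu$. If $J'$ is a singleton, then $b=n-p$. Otherwise $u'-|J'|>\mu$, because $J'$ is clear and $\mu$ is a mark.

It remains to cover $[b,n-p)$. Let $J=[u,v)$ be the piece containing $n-2p$. Lemma 14 gives a retained leader $r=p-q$ and a formula for $D_q$ on $[0,v)$, of norm at most $(\lambda+4)\rho$. For $p\le y<n-p$,
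$$D_q(y)=D_p(y+q-p)+D_q(y-p)-D_p(y-p).\tag{9}$$
On the right, $D_q$ is evaluated below $n-2p<v$, and $D_p$ is evaluated below $n-2p+H<b$. Hence (9) gives a formula for $D_q$ on $[p,n-p)$, of norm at most $(\lambda+6)\rho$.

Choose an origin $a$ with $\max(u,\mu)\le a\le b$. If $u\le\mu$, take $a=\mu$. Otherwise, take the first multiple of $H$ that is at least $u$; it is below $n-2p+H<b$. Since
$$r+u\le r+n-2p\le n-r\qquad\text{and}\qquad a\le b\le n-r,$$
the link (8) was sketched.

We claim that $a-q\ge p$. This is immediate if $q=0$. Otherwise
$$q<\gamma|J|<\gamma u\le(n-2p)/2\le\mu-p.$$
Consequently, the identity $D_r(y+q)=D_p(y)-D_q(y)$, applied for $y\in[a-q,n-p)$, bounds the norm of the link (8) by $(\lambda+7)\rho$. The link passes the test at $3\lambda\rho$. Using it and (9) in (1), we obtain a formula for $D_p$ on $[b,n-p)$.

**Case 3: $p>n/2$, with two passes.** In the second pass, sketch the link $(r,[0,n-r))$ for every retained leader $r$.

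Define $J'$, $r'$ and $q'$ as in Case 2. The norm of $D_{r'}$ on $[0,u')$ is at most $2\rho$. By (1) and Lemma 14, its norm on $[u',n-r')$ is at most $(\lambda+5)\rho$. The new link for $r'$ therefore passes the test at $3\lambda\rho$. The identity $D_p(y)=D_{r'}(y+q')+D_{q'}(y)$ gives a formula on all of $[0,n-p)$.

**Conclusion.** A formula satisfying (M2) or (5) has at most $2ML$ atoms. Each case uses at most seven copies of such formulas and one further link, so the total is at most $s$.

The algorithm attempts this construction at every radius. It gives up if an ingredient is missing or the additional link fails its test. Every formula it completes is correct, because it is built from exact identities and light links. Lemma 6 finishes the proof. ∎

### Proof of Theorem 3

Encode symbols by standard basis vectors, and run the algorithm of Theorem 2 with $\varepsilon=1/2$. Let $\rho$ be the smallest radius with $\rho^2\ge2k$.

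At this radius, append to every substring sketch a CountSketch with parameter $\kappa=(18\lambda\rho)^2=\tilde O(k)$. By linearity, every link then has such a sketch too. By a union bound over all links, each coordinate of each light link is estimated to within $1/3$, and is recovered exactly by rounding. Every formula at this radius can therefore be evaluated exactly, one position at a time.

If $\operatorname{mis}(p)\le k$, then $\psi(p,n)\le\rho$, so the algorithm obtains a formula for $D_p$ on $[0,n-p)$. For every $p$ for which it obtains a formula, count the positions where $D_p$ is nonzero, and report $p$ if there are at most $k$. At each such position, $D_p(y)$ is a difference of two basis vectors and identifies both symbols.

We store polylogarithmically many sketches, each of $\tilde O(k)$ bits. ∎
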